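\documentclass[12pt]{article}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}

\title{A Sylvester--Gallai theorem for curves of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a finite set of points in $\R^2$ does not lie on an algebraic curve of degree $d$, then some curve of degree $d$ contains exactly $d(d+3)/2$ of the points and is determined by them.
This settles a 1988 conjecture of Wiseman and Wilson in all degrees and for sets of all sizes.
The conjecture was known for lines and conics, and in a weaker form for cubics.
\end{abstract}

\section{Introduction}

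The starting point of this paper is the following theorem, whose history is told in \cite{GT}.

\begin{theorem}[Sylvester--Gallai]\label{thm:SG}
Every finite non-collinear set $A\subset\R^2$ meets some line in exactly two points.
\end{theorem}

Elliott \cite{E} found an analogue for circles, and Wiseman and Wilson \cite{WW} found one for conics.
To describe the general problem, let a \emph{curve of degree $d$} be the zero set in $\R^2$ of a polynomial of degree $d$, which may be reducible.
Such a curve is \emph{determined} by a subset if its polynomial is, up to scaling, the only nonzero polynomial of degree at most $d$ that vanishes on the subset.
This takes at least $d(d+3)/2$ points.
We call a curve of degree $d$ \emph{ordinary} for $A$ if it contains exactly $d(d+3)/2$ points of $A$ and is determined by them.

Wiseman and Wilson proved that a finite set that does not lie on a conic has an ordinary conic; shorter proofs appear in \cite{Polish, BVZ, CZ}.
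They conjectured the corresponding statement for every degree (see also \cite[Problem 7.2.3]{BMP} and \cite[Conjecture 1.4]{Hu}).
Cohen and de Zeeuw \cite{CZ} obtained the following result for $d=3$.

\begin{theorem}[Cohen--de Zeeuw]\label{thm:CZ}
Suppose that a finite set $A\subset\R^2$ has at least $250$ points and does not lie on a cubic.
Then some cubic meets $A$ in exactly nine points.
\end{theorem}

Their cubic need not be determined by the nine points, and they raised the possibility that the conjecture fails in higher degree.
For general $d$, the closest result that we know is due to Huicochea \cite{Hu}.
He showed that a sufficiently large set $A$, not on a curve of degree $d$, determines $\Omega_d(|A|^d)$ curves of degree $d$ with at most $(3d^2-3d+4)/2$ points of $A$ each.
This number of points exceeds $d(d+3)/2$ for all $d\geq 3$.
He also proved the conjecture for large sets in which every $d(d+3)/2$ points lie on only one curve of degree $d$.

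Our main theorem is the full conjecture.

\begin{theorem}\label{thm:main}
Let $d\geq 1$, and let $A\subset \R^2$ be a finite set that does not lie on a curve of degree $d$.
Then there is a curve of degree $d$ that contains exactly $d(d+3)/2$ points of $A$ and is determined by these points.
In fact, there are at least $2^{-\binom{d+2}{2}}|A|$ such curves.
\end{theorem}

Already for $d=3$ this strengthens Theorem \ref{thm:CZ} in two ways: there is no condition on $|A|$, and the cubic is determined by its nine points.

As in \cite{WW, BVZ, CZ, Hu}, we view the points of $A$ as linear conditions on polynomials.
In those papers most of the points of the curve are fixed in advance, to reduce the problem to a space of low dimension.
We work in the full space of polynomials instead.
The difficulty there is that the direct generalization of Theorem \ref{thm:SG} to higher dimensions is false.
Motzkin \cite{Mo} observed that if we put three points on each of two skew lines in $\R^3$, then no plane is spanned by three of the points and avoids the others.
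Hansen \cite{Ha} proved a substitute: a finite spanning set always spans a hyperplane in which all of its points but one lie in a flat of codimension two.
That flat may contain many points, however.

The key step in our proof is to show that every counterexample contains a configuration like Motzkin's.
A \emph{circuit} is a minimal linearly dependent set of vectors, and two circuits are \emph{skew} if their spans meet only in $0$.

\begin{theorem}\label{thm:linear}
Let $E$ be a finite set of nonzero, pairwise non-proportional vectors that span a real vector space of dimension $r\geq 2$.
Suppose that no two circuits in $E$ are skew.
Then at least $2^{-r}|E|$ linear hyperplanes, and in particular at least one, contain exactly $r-1$ vectors of $E$ and are spanned by them.
\end{theorem}

Matroids without skew circuits have been studied for other reasons \cite{OP, DFGO}, but Theorem \ref{thm:linear} appears to be new.
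Its proof develops the nearest-hyperplane argument of Motzkin and Hansen, and the counting step follows Kelly and Moser \cite{KM}.
To deduce Theorem \ref{thm:main}, we show that the conditions imposed by points of the plane on curves of degree $d$ never contain two skew circuits.
This rests on ideas around the Cayley--Bacharach theorem \cite{EGH, GKR}.
We prove everything that we use.

Section \ref{sec:defs} sets up the terminology.
We prove Theorem \ref{thm:linear} in Section \ref{sec:vertices} and Theorem \ref{thm:main} in Section \ref{sec:curves}.
Section \ref{sec:conclusion} discusses surfaces and the number of ordinary curves.

\section{Definitions and lemmas}\label{sec:defs}

We write $\langle\,\cdot\,\rangle$ for linear span.
Let $V$ be a real vector space of dimension $r\geq 1$.
An \emph{arrangement} on $V$ is a finite set $E\subset V^*$ of nonzero, pairwise non-proportional linear forms that span $V^*$.
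For $v\in V$ we put
\[E_v=\{g\in E: g(v)=0\}.\]
A nonzero vector $v$ is a \emph{vertex} if $\dim\langle E_v\rangle=r-1$, in which case $\langle E_v\rangle$ consists of all forms that vanish at $v$.
A vertex $v$ is \emph{ordinary} if $E_v$ is linearly independent.
Up to scaling, the ordinary vertices correspond to the hyperplanes of $V^*$ that are counted in Theorem \ref{thm:linear}.

There are finitely many vertices up to scaling.
They span $V$, since the dual of a basis contained in $E$ consists of vertices.
A \emph{chart} is a form $\omega\in V^*$ that vanishes at no vertex.
Given a chart, we let $X$ be the finite set of vertices $v$ with $\omega(v)=1$, and for $v\in X$ we define
\[\Delta=\{\phi\in V^*:\phi(u)\geq 0 \text{ for all } u\in X\},
\qquad
\Delta_v=\{\phi\in\Delta:\phi(v)=0\}.\]
Informally, the smaller $\Delta_v$ is, the deeper $v$ lies in the convex hull of $X$.

\begin{lemma}\label{lem:between}
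Suppose that $u\in X$ lies strictly between two other points of $X$ on an affine line $\ell$.
Then every form in $\Delta_u$ vanishes on $\ell$.
In particular, $\Delta_u\subseteq\Delta_v$ for every $v\in X\cap \ell$.
\end{lemma}
\begin{proof}
An affine function on a line that is zero at a point, and nonnegative at a point on each side of it, is identically zero.
\end{proof}

Our induction will use the following construction.
Let $r\geq 2$, $v\in X$ and $e\in E\backslash E_v$, and set
\[W=\ker e,\qquad E'=\{g|_W: g\in E_v\}.\]
Since $V=W\oplus\langle v\rangle$, restriction to $W$ is an isomorphism from $\langle E_v\rangle$ to $W^*$.
Thus $E'$ is an arrangement on $W$ with the same linear dependencies as $E_v$.

\begin{lemma}\label{lem:restriction}
Let $w$ be a vertex of $E'$, and let $g\in E\backslash E_v$.
Then every nonzero $u\in\langle v,w\rangle$ with $g(u)=0$ is a vertex of $E$.
\end{lemma}
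\begin{proof}
The forms in $E_v\cap E_w$ vanish at $u$ and span a space of dimension $r-2$.
The form $g$ also vanishes at $u$, and it is not in that space because $g(v)\neq0$.
\end{proof}

Taking $g=e$ shows that every vertex of $E'$ is a vertex of $E$, so $\omega|_W$ is a chart for $E'$.
We write $X'$, $\Delta'$, $E'_w$ and $\Delta'_w$ for the objects associated with $E'$ and this chart.
Then $X'\subseteq X$, and therefore
\begin{equation}\label{eq:restrict}
\phi|_W\in\Delta'\quad\text{for every }\phi\in\Delta.
\end{equation}

We now turn to polynomials.
Let $P_k$ be the space of polynomials in $\R[x,y]$ of degree at most $k$, with $P_k=\{0\}$ for $k<0$.
We have $\dim P_k=\binom{k+2}{2}$ for $k\geq -2$.
For a finite set $Z\subset\R^2$ we put
\[S^k_Z=\{g\in P_k: g(p)=0\text{ for all }p\in Z\},\qquad h_Z(k)=\dim P_k-\dim S^k_Z.\]
So $h_Z(k)$ is the dimension of the space of functions on $Z$ obtained by restricting $P_k$.

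Each point $p\in\R^2$ gives an \emph{evaluation form} $g\mapsto g(p)$ on $P_d$.
We call $Z$ a \emph{$d$-circuit} if the evaluation forms of its points are a circuit in $P_d^*$.
In that case $|Z|\geq 2$ and $h_Z(d)=|Z|-1$, and there are real numbers $\lambda_p$, \emph{all nonzero}, such that
\begin{equation}\label{eq:relation}
\sum_{p\in Z}\lambda_p\, g(p)=0\quad\text{for every }g\in P_d.
\end{equation}
The following inequality is well known; see Geramita, Kreuzer, and Robbiano \cite{GKR}.

\begin{lemma}\label{lem:duality}
If $Z$ is a $d$-circuit and $0\leq k\leq d$, then $h_Z(k)+h_Z(d-k)\leq |Z|$.
\end{lemma}
\begin{proof}
The bilinear form $(s,t)\mapsto\sum_{p\in Z}\lambda_p s(p)t(p)$ on $\R^Z$ is nondegenerate.
By \eqref{eq:relation}, the restrictions of $P_k$ and $P_{d-k}$ to $Z$ are orthogonal with respect to it.
\end{proof}

\section{Ordinary vertices}\label{sec:vertices}

In this section we prove Theorem \ref{thm:linear}.
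Throughout, $E$ is an arrangement on a space $V$ of dimension $r\geq 2$, and $\omega$ is a chart.

Let $v\in X$ and $e\in E\backslash E_v$, and define $W$, $E'$ and $X'$ as above.
We say that $v$ is \emph{adjacent} to $e$ if, for every $w\in X'$, the open segment between $v$ and $w$ contains no vertex of $E$.
The first lemma lets us move from any vertex to one that is adjacent to $e$, without enlarging $\Delta_v$.

\begin{lemma}\label{lem:nearest}
If $v_0\in X$ and $e\in E\backslash E_{v_0}$, then there is a vertex $v\in X$ that is adjacent to $e$ and satisfies $\Delta_v\subseteq\Delta_{v_0}$.
\end{lemma}
\begin{proof}
Among all $v\in X$ with $e(v)\neq 0$ and $\Delta_v\subseteq\Delta_{v_0}$, choose one that minimizes $|e(v)|$.
Suppose that a vertex $u$ lies strictly between $v$ and some $w\in X'$.
Then $\omega(u)=1$, so $u\in X$, and $\Delta_u\subseteq\Delta_v$ by Lemma \ref{lem:between}.
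Since $e(w)=0$, we also have $0<|e(u)|<|e(v)|$.
This contradicts the choice of $v$.
\end{proof}

To make the induction work, we prove a statement that needs no hypothesis on skew circuits.
Let $w\in X$, let $C\subseteq E$ be a circuit, and let $U$ be a linear subspace of $V^*$.
We call the triple $(w,C,U)$ \emph{good} if
\begin{enumerate}
\item[(i)] $U\cap\langle C\rangle=\{0\}$;
\item[(ii)] $\Delta_w\subseteq U$;
\item[(iii)] the forms in $E_w\backslash U$ are linearly independent modulo $U$.
\end{enumerate}
Conditions (i) and (iii) are the ones that give an ordinary vertex.

\begin{lemma}\label{lem:goodordinary}
If $(w,C,U)$ is good and no two circuits in $E$ are skew, then $w$ is ordinary.
\end{lemma}
\begin{proof}
By (i), a circuit in $E_w\cap U$ would be skew to $C$.
So $E_w\cap U$ is linearly independent, and together with (iii) this shows that $E_w$ is linearly independent.
\end{proof}

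Condition (ii) is what allows us to pass from $E'$ to $E$.

\begin{lemma}\label{lem:lift}
Suppose that $v$ is adjacent to $e$ and that $(w,C',U')$ is a good triple for $E'$.
Then $E$ has a good triple $(w,C,U)$ with the same vertex $w$.
\end{lemma}
\begin{proof}
Let $C\subseteq E_v$ be the circuit that restricts to $C'$, and let
\[U=\{\phi\in V^*:\phi|_W\in U'\}.\]
A form in $U\cap\langle C\rangle$ restricts to an element of $U'\cap\langle C'\rangle=\{0\}$.
Restriction is injective on $\langle E_v\rangle$, so (i) holds.
If $\phi\in\Delta_w$, then \eqref{eq:restrict} gives $\phi|_W\in\Delta'_w\subseteq U'$, so (ii) holds.

For (iii), consider a form $g\in E\backslash E_v$, and let $\sigma\in\{1,-1\}$ be the sign of $g(v)$.
We claim that $\sigma g|_W\in\Delta'$.
Otherwise $\sigma g(w')<0$ for some $w'\in X'$, and then $g$ vanishes at a point strictly between $v$ and $w'$.
That point is a vertex by Lemma \ref{lem:restriction}, contrary to the assumption that $v$ is adjacent to $e$.
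This proves the claim.

If moreover $g(w)=0$, then $\sigma g|_W\in\Delta'_w\subseteq U'$, so $g\in U$.
Hence $E_w\backslash U\subseteq E_v$, and restriction maps $E_w\backslash U$ bijectively onto $E'_w\backslash U'$.
Restriction also induces an isomorphism $V^*/U\to W^*/U'$, so (iii) for $E$ follows from (iii) for $E'$.
\end{proof}

\begin{lemma}\label{lem:goodexists}
If $E$ is linearly dependent, then it has a good triple.
\end{lemma}
\begin{proof}
We use induction on $r$.
Choose $v_0\in X$ so that $\Delta_{v_0}$ is minimal under inclusion, and choose any $e\in E\backslash E_{v_0}$.
Lemma \ref{lem:nearest} gives a vertex $v\in X$ that is adjacent to $e$ and for which $\Delta_v$ is still minimal.
We distinguish two cases.

\medskip
\noindent\textbf{Case 1:} $E_v$ is linearly dependent.

Then $E'$ is a linearly dependent arrangement in dimension $r-1$.
Since its forms are nonzero and pairwise non-proportional, we have $r-1\geq 2$; in particular, this case does not occur when $r=2$.
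By induction $E'$ has a good triple, and by Lemma \ref{lem:lift} so does $E$.

\medskip
\noindent\textbf{Case 2:} $E_v$ is linearly independent.

Write $E_v=\{g_1,\ldots,g_{r-1}\}$, so that $e,g_1,\ldots,g_{r-1}$ is a basis of $V^*$.
Since $E$ is dependent, it contains a further form
\[g=c\,e+c_1g_1+\cdots+c_{r-1}g_{r-1},\]
and $c\neq0$ because $g\notin E_v$.
Put $J=\{j:c_j\neq0\}$ and
\[C=\{e,g\}\cup\{g_j:j\in J\},\qquad U=\langle g_i: i\notin J\rangle.\]
Then $C$ is a circuit, and $(v,C,U)$ satisfies (i) and (iii).

To check (ii), fix $j\in J$.
Let $w_j\in X'$ be the vertex at which $e$ and all the $g_i$ with $i\neq j$ vanish, and note that $g_j(w_j)\neq0$.
We have $g(v)\neq0$ and $g(w_j)=c_jg_j(w_j)\neq0$.
So $g$ vanishes at a nonzero vector of $\langle v,w_j\rangle$ that is proportional to neither $v$ nor $w_j$.
By Lemma \ref{lem:restriction} this vector is a vertex, and after scaling it lies in $X$.
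Thus the affine line $\ell$ through $v$ and $w_j$ contains three points of $X$.

Let $u$ be the middle one of these three points (possibly $u=v$).
Lemma \ref{lem:between} gives $\Delta_u\subseteq\Delta_v$, so $\Delta_u=\Delta_v$ by minimality.
By the same lemma, every $\phi\in\Delta_v$ vanishes on $\ell$, and in particular at $w_j$.
Since $\phi(v)=0$, we can write $\phi=\sum_i b_ig_i$, and then $\phi(w_j)=0$ means that $b_j=0$.
This holds for all $j\in J$, so $\phi\in U$.
Hence $(v,C,U)$ is good.
\end{proof}

Lemmas \ref{lem:goodordinary} and \ref{lem:goodexists} already give one ordinary vertex.
To get the number stated in Theorem \ref{thm:linear}, we start the argument from each form in turn.

\begin{proof}[Proof of Theorem \ref{thm:linear}]
We regard $E$ as an arrangement on the dual space, and we fix a chart.
Let $e\in E$.
Since the vertices span $V$, some vertex lies outside $\ker e$, so by Lemma \ref{lem:nearest} there is a vertex $v\in X$ adjacent to $e$.
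If $v$ is not ordinary, then $E'$ is dependent.
In that case Lemmas \ref{lem:goodexists}, \ref{lem:lift} and \ref{lem:goodordinary} give an ordinary vertex $w$ of $E$ with $w\in X'\subset\ker e$.
Thus, for every $e\in E$, some ordinary vertex is adjacent to $e$ or lies in $\ker e$.

Now fix an ordinary vertex $v\in X$, with $E_v=\{g_1,\ldots,g_{r-1}\}$.
It lies in the kernels of exactly $r-1$ forms of $E$.
For each $j$, let $\ell_j$ be the affine line on which $\omega=1$ and $g_i=0$ for all $i\neq j$.
If $v$ is adjacent to $e$, then $\ker e$ meets $\ell_j$ in a vertex $w_j\neq v$, with no vertex between $v$ and $w_j$.
There are at most two possibilities for each $w_j$, and $w_1,\ldots,w_{r-1}$ span $\ker e$.
So $v$ is adjacent to at most $2^{r-1}$ forms of $E$.

It follows that $X$ contains at least $|E|/(2^{r-1}+r-1)\geq 2^{-r}|E|$ ordinary vertices.
\end{proof}

\begin{remark}
Two circuits cannot be skew if each spans more than half of the dimensions.
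Hence, if a finite set spans $\R\PP^n$, where $n\geq 2$, and every $\lfloor (n+3)/2\rfloor$ of its points are independent, then some hyperplane is spanned by $n$ of the points and contains no others.
For $n=2$ this is Theorem \ref{thm:SG}.
The usual hypothesis for this conclusion, as in \cite{BM}, is that every $n$ points are independent.
\end{remark}

\section{Ordinary curves}\label{sec:curves}

It remains to show that two $d$-circuits never give skew circuits in $P_d^*$.
Counting the dimensions of the two spans is not enough, since $d+2$ collinear points already form a $d$-circuit.
Instead we use the fact that, if $f$ is a polynomial of least degree vanishing on a $d$-circuit, then there are few polynomials in $P_d$ that vanish on the circuit apart from the multiples of $f$.
In the language of algebraic curves, they cut out a special linear series on the curve $f=0$, so the relevant dimension is at most the genus.
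This is a form of Cayley--Bacharach duality (see \cite{EGH}).
We give a direct proof, which allows the curve to be singular or reducible.

\begin{lemma}\label{lem:genus}
Let $Z$ be a $d$-circuit, let $f$ be a nonzero polynomial of least degree that vanishes on $Z$, and let $a=\deg f$.
Then $fP_{d-a}$ has codimension at most $\binom{a-1}{2}$ in $S^d_Z$.
\end{lemma}
\begin{proof}
After a linear change of coordinates and a scaling of $f$, we can assume that $f$ is monic of degree $a$ in $y$, and that the points $p=(x_p,y_p)$ of $Z$ have distinct $x$-coordinates.
We work in the ring $R=\R(x)[y]$.
The degree of a rational function of $x$ is the degree of its numerator minus that of its denominator, and we put
\[\deg\sum_j r_j(x)y^j=\max_j\,(j+\deg r_j),\]
with $\deg 0=-\infty$.
On $\R[x,y]$ this is the total degree.
We have $\deg(g+h)\leq\max(\deg g,\deg h)$ and $\deg (gh)\leq \deg g+\deg h$.

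For $g\in R$, let $\overline{g}$ be the remainder of $g$ on division by $f$, as polynomials in $y$.
The map $g\mapsto\overline g$ is $\R(x)$-linear, and it preserves $\R[x,y]$ because $f$ is monic.
Each step of the division cancels a term $r_j(x)y^j$ by subtracting $r_j(x)y^{j-a}f$, which has the same degree as that term.
Hence $\deg\overline g\leq\deg g$.

With $\lambda_p$ as in \eqref{eq:relation}, define
\[f_p(x,y)=\frac{f(x,y)-f(x,y_p)}{y-y_p}\in\R[x,y],
\qquad
\rho=\sum_{p\in Z}\frac{\lambda_p\,f_p(x,y)}{x-x_p}\in R.\]
We establish three properties of $\rho$.

\medskip
\noindent\textbf{Claim 1:} $\deg\rho\leq a-d-3$.

The polynomial $(f(x,y)-f(x,t))/(y-t)$ is a linear combination of monomials $x^iy^jt^l$ with $i+j+l\leq a-1$.
So $\rho$ is a linear combination of the elements $x^iy^js_l(x)$ with $i+j+l\leq a-1$, where
\[s_l(x)=\sum_{p\in Z}\frac{\lambda_p\,y_p^l}{x-x_p}
=\sum_{k\geq0}x^{-k-1}\sum_{p\in Z}\lambda_p\,x_p^ky_p^l\]
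for large $|x|$.
By \eqref{eq:relation}, the inner sum is zero when $k+l\leq d$.
Therefore $\deg s_l\leq l-d-2$, and $\deg\rho\leq(a-1)-d-2$.

\medskip
\noindent\textbf{Claim 2:} For $g\in\R[x,y]$, we have $\overline{g\rho}\in\R[x,y]$ if and only if $g$ vanishes on $Z$.

We have
\[\overline{g\rho}=\sum_{p\in Z}\frac{\lambda_p\,\overline{gf_p}}{x-x_p}.\]
The $x_p$ are distinct and the $\lambda_p$ are nonzero.
So this is a polynomial if and only if, for each $p\in Z$, the polynomial $\overline{gf_p}$ becomes zero when we set $x=x_p$.
Setting $x=x_p$ in $\overline{gf_p}$ gives the remainder of $g(x_p,y)f_p(x_p,y)$ on division by $f(x_p,y)$.
Since $f(p)=0$, we have $f(x_p,y)=(y-y_p)f_p(x_p,y)$, so this remainder is $g(p)f_p(x_p,y)$.
As $f_p(x_p,y)$ is monic of degree $a-1$, the remainder is zero exactly when $g(p)=0$.

\medskip
\noindent\textbf{Claim 3:} $f$ and $\rho$ are coprime in $R$.

Let $q$ be their monic greatest common divisor, and write $f=qf_1$.
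By Gauss's lemma, $q$ and $f_1$ lie in $\R[x,y]$.
Since $f$ divides $f_1\rho$, we have $\overline{f_1\rho}=0$, so $f_1$ vanishes on $Z$ by Claim 2.
The minimality of $\deg f$ now forces $q=1$.

\medskip
By Claims 1 and 2, the rule $g\mapsto\overline{g\rho}$ defines a linear map $S^d_Z\to P_{a-3}$.
If $g$ is in its kernel, then $f$ divides $g$ in $R$ by Claim 3, and hence in $\R[x,y]$ because $f$ is monic.
So the kernel is $fP_{d-a}$, and the lemma follows from $\dim P_{a-3}=\binom{a-1}{2}$.
\end{proof}

The annihilator of the evaluation forms of $Z$ is $S^d_Z$.
Thus two $d$-circuits $Z_1,Z_2$ give skew circuits in $P_d^*$ exactly when $S^d_{Z_1}+S^d_{Z_2}=P_d$.
We now rule this out.

\begin{lemma}\label{lem:noskew}
If $Z_1$ and $Z_2$ are $d$-circuits, then $S^d_{Z_1}+S^d_{Z_2}\neq P_d$.
\end{lemma}
\begin{proof}
Let $f$ be a nonzero polynomial of least degree among those that vanish on at least one of the two sets, and let $a=\deg f\geq1$.
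By symmetry we can assume that $f$ vanishes on $Z_1$.
If $a>d$, then both spaces are zero and we are done, so let $a\leq d$.

Suppose that $S^d_{Z_1}+S^d_{Z_2}=P_d$.
Then $S^d_{Z_1}$ and $P_d$ restrict to the same space of functions on $Z_2$, which has dimension $|Z_2|-1$.
The restriction of $fP_{d-a}$ to $Z_2$ has dimension at most $h_{Z_2}(d-a)$.
Applying Lemma \ref{lem:genus} to $Z_1$ and then Lemma \ref{lem:duality} to $Z_2$, we get
\[|Z_2|-1\;\leq\; h_{Z_2}(d-a)+\binom{a-1}{2}\;\leq\; |Z_2|-h_{Z_2}(a)+\binom{a-1}{2},\]
and so
\begin{equation}\label{eq:small}
h_{Z_2}(a)\leq\binom{a-1}{2}+1.
\end{equation}
If $a=1$, this is false, because $Z_2$ has at least two points and so $h_{Z_2}(1)\geq2$.
If $a\geq2$, we use that no nonzero polynomial of degree less than $a$ vanishes on $Z_2$.
This gives
\[h_{Z_2}(a)\geq h_{Z_2}(a-1)=\binom{a+1}{2}=\binom{a-1}{2}+2a-1,\]
which again contradicts \eqref{eq:small}.
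\end{proof}

The main theorem follows by combining this lemma with Theorem \ref{thm:linear}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $V=P_d$ and $r=\binom{d+2}{2}$, so that $r-1=d(d+3)/2$.
Let $E$ be the set of evaluation forms of the points of $A$.
These forms are nonzero and pairwise non-proportional, because $P_d$ contains $1$, $x$ and $y$.
No nonzero polynomial in $P_d$ vanishes on $A$, since multiplying it by a power of $x$ would give a curve of degree $d$ containing $A$.
So $E$ spans $V^*$.
By Lemma \ref{lem:noskew}, no two circuits in $E$ are skew.

Theorem \ref{thm:linear} now gives at least $2^{-r}|A|$ pairwise non-proportional ordinary vertices.
Each of them is a nonzero polynomial $f\in P_d$ that vanishes at exactly $r-1$ points of $A$, and whose scalar multiples are the only polynomials in $P_d$ that vanish at those points.
The degree of $f$ is exactly $d$, since otherwise $xf$ would be another such polynomial.
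Hence $f$ defines an ordinary curve.
Non-proportional vertices give different curves, because they vanish on different subsets of $A$.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} also holds for finite sets in $\R\PP^2$, since we can choose the line at infinity to avoid the set.
\end{remark}

\section{Conclusion}\label{sec:conclusion}

Theorem \ref{thm:main} shows that the Sylvester--Gallai theorem holds for plane curves of every degree.
The plane enters only through Lemma \ref{lem:noskew}, and it cannot be replaced by $\R^3$ for any $d$.
To see this, let $M=\binom{d+3}{3}$ and take two skew lines with $M$ points on each.
The polynomials of degree at most $d$ that vanish on both lines form a space of dimension $M-2d-2$.
So we can add $M-2d-2$ further points to get a set that lies on no surface of degree $d$.
A surface of degree $d$ that contains one of the lines has at least $M$ points of this set, and any other has at most $2d+(M-2d-2)=M-2$.
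Thus no surface of degree $d$ contains exactly $M-1$ of the points.

We do not determine the minimum number of ordinary curves.
Our lower bound is linear in $n=|A|$, whereas there are sets with at most $\binom{n-\binom{d+1}{2}}{d}$ ordinary curves \cite{Hu}: take $\binom{d+1}{2}$ points that lie on no curve of degree $d-1$, and put the remaining points on a line avoiding them.
We expect that $n^d$ is the correct order of magnitude.
This is known for $d=1$ \cite{KM} and for $d=2$ \cite{BVZ, Hu}.
A natural approach would be to fix $d-1$ points and apply Theorem \ref{thm:linear} to the curves through them, but skew circuits can then appear, for instance on two lines through a fixed point.
We leave this question open.

\end{document}
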